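# The exact superlinear rate of BFGS and DFP

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rodomanov and Nesterov asked whether the classical quasi-Newton methods converge like $c^{k^2}$, like $c^{k^3}$, or like $k^{-k}$. The best upper bounds obtained since then have the form $(K/k)^k$. We prove that the worst-case function error of unit-step BFGS in dimension $n\ge2$ is
$$2^{-(1+o(1))\,k^2/(n-1)}.$$
The same holds for DFP and the whole convex Broyden class. The upper bound is non-asymptotic. For BFGS it takes effect locally after $O(n(1+\ln\kappa))$ iterations, where $\kappa$ is the condition number, and it holds globally with an Armijo–Wolfe line search. The matching lower bound holds on quadratics in every dimension.

## 1. Introduction

To minimize $f:\mathbb R^n\to\mathbb R$, the classical methods start from $x_0$ and $B_0\succ0$ and iterate
$$x_{k+1}=x_k-\alpha_kB_k^{-1}g_k,\qquad g_k=\nabla f(x_k),\qquad \alpha_k>0,$$
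$$B_{k+1}=(1-\phi_k)\Big(B_k-\frac{B_kss^TB_k}{s^TB_ks}\Big)+\phi_k\Big(I-\frac{ys^T}{y^Ts}\Big)B_k\Big(I-\frac{sy^T}{y^Ts}\Big)+\frac{yy^T}{y^Ts}.\tag{1}$$
Here $s=s_k=x_{k+1}-x_k$ and $y=y_k=g_{k+1}-g_k$. The choice $\phi_k=0$ is BFGS, $\phi_k=1$ is DFP, and $\phi_k\in[0,1]$ is the convex Broyden class. We write $x^*$ for the minimizer and $\Delta_k=f(x_k)-f(x^*)$.

### Previous results

Superlinear convergence with unit steps goes back to [1, 3]. Rodomanov and Nesterov [15] asked for its rate. They obtained an explicit rate for new *greedy* methods, which use Hessian information, and left the classical methods open. The best bounds known to me are as follows, with absolute constants suppressed.

| Method | Bound on $\Delta_k/\Delta_0$ for large $k$ | Uses Hessian information |
|---|---|---|
| Greedy methods [15], sharpened BFGS [7] | $e^{-k^2/(n\kappa)}$ | yes |
| Refined greedy and random methods [10] | $e^{-k^2/n}$ | yes |
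| Classical BFGS, local [16, 17] | $(n\ln\kappa/k)^k$ | no |
| Classical DFP, local [16, 17] | $(n\kappa\ln\kappa/k)^k$ | no |
| BFGS and DFP, local, with accurate $B_0$ [8] | $k^{-k}$ | no |
| BFGS with inexact line search, global [6, 9, 14] | $(K/k)^k$, $K$ problem-dependent | no |

Thus an exponent quadratic in $k$ was known for the modified methods, against $k\ln k$ for the classical ones. Exact line search is a different regime, in which the methods terminate on quadratics; see [11, 13, 18].

### New results

Let $n\ge2$ and let $f\in C^2$ be strongly convex. Put $A=\nabla^2f(x^*)$ and $r(x)=\sqrt{2(f(x)-f(x^*))}$. We assume
$$(1+Mr(x))^{-1}A\preceq\nabla^2f(x)\preceq(1+Mr(x))A\qquad\text{for all }x.\tag{2}$$
This holds with $M=L_2/\mu^{3/2}$ if $f$ is $\mu$-strongly convex with $L_2$-Lipschitz Hessian. It also holds if $f$ is $M$-strongly self-concordant in the sense of [15], since $r(x)=\|x-x^*\|_{\nabla^2f(z)}$ for some $z$ by Taylor's theorem.

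Let $\omega(b)=b-1-\ln b$, and let $\Psi(B)=\operatorname{tr}B-n-\ln\det B\ge0$ be the potential of Byrd and Nocedal [2]. The letters $C,c$ denote positive absolute constants that may change from line to line. Our rate is
$$\boxed{\ \log_2\frac{\Delta_k}{\Delta_0}\le-\frac{k^2}{n-1}\Big(1-C\sqrt{K/k}\Big)\qquad\text{for all }k\ge1.\ }\tag{3}$$

**Theorem 1 (upper bounds).**

**(a) Local.** Assume (2), $A\preceq B_0\preceq\kappa A$, and $\alpha_k\equiv1$. Let $K=n(1+\ln\kappa)$ for BFGS, and $K=n\kappa$ for arbitrary $\phi_k\in[0,1]$. If $Mr(x_0)\le c/\min\{\kappa,K\}$, then (3) holds.

**(b) Global.** Assume (2) and $\mu I\preceq\nabla^2f\preceq LI$, and put $\kappa=L/\mu$. Run BFGS from any $x_0$ and $B_0\succ0$ with steps satisfying
$$f(x_{k+1})\le f(x_k)+c_1g_k^Ts_k,\qquad g_{k+1}^Ts_k\ge c_2g_k^Ts_k,$$
where $0<c_1<1/2$ and $c_1<c_2<1$. Take $\alpha_k=1$ whenever it is admissible. Then (3) holds with $C=C(c_1,c_2)$ and
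$$K=n+\Psi(A^{-1/2}B_0A^{-1/2})+Mr(x_0)\big(\kappa+\Psi(B_0/L)\big).$$

**(c) Asymptotic.** Let $f$ be any $C^2$ function with $\nabla f(x^*)=0$, $\nabla^2f(x^*)\succ0$, and Hessian Lipschitz at $x^*$. Every run with $\phi_k\in[0,1]$, $B_k\succ0$, eventually unit steps, and $\sum_k\|x_k-x^*\|<\infty$ satisfies $\Delta_k\le2^{-k^2/(n-1)+O(k^{3/2})}$.

Part (a) covers the initialization $B_0=LI$ of [15, 17], with $\kappa=L/\mu$. In (b), $K-n$ is the starting moment of the $(K/k)^k$ bound in [6].

**Theorem 2 (lower bounds).** Take $B_0=I$, unit steps, and $f(x)=\frac12x^TAx$.

**(a)** For every $n\ge2$ there is $C_n$ such that for every $k\ge C_n$ there are $\frac12I\preceq A\preceq I$ and $x_0\neq0$ with
$$\Delta_k\ge2^{-k^2/(n-1)-C_nk\ln k}\Delta_0$$
for every choice of the parameters $\phi_j\in[0,1]$.

**(b)** For every fixed sequence $\phi_j\in[0,1]$ there is a single such problem in $\mathbb R^2$, and hence in every $\mathbb R^n$ with $n\ge2$, for which $\Delta_k=2^{-k^2+O(k)}$.

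So the answer to the question in [15] is $c^{k^2}$, and the constant $1/(n-1)$ in (3) is optimal in every dimension. Classical BFGS, using gradients only, has an exponent larger by a factor of order $\kappa$ than the one proved for the greedy methods in [15].

By (3), relative accuracy $\epsilon$ is reached in
$$O\big(K+\sqrt{n\ln(1/\epsilon)}\big)$$
iterations. The earlier bounds for classical methods give order $\ln(1/\epsilon)/\ln\ln(1/\epsilon)$ as $\epsilon\to0$.

The bound (3) is informative only for $k\ge CK$, and I have not computed $C$. For $n\ge3$ the instance in Theorem 2(a) depends on $k$, as is usual for worst-case bounds. I do not claim that a single instance attains the constant $1/(n-1)$.

### Idea of the proof

The matrices $B_k$ need not converge to $A$ [3, 5], so the contraction argument of [15] is unavailable. Earlier analyses of the classical methods use one potential to show that the error ratios are square summable, which yields only $(K/k)^k$.

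We use a potential for each scale $t>0$. In coordinates where $A=I$, it is
$$\Phi_t(B)=\tfrac12\ln\det\big(I+(B-I)^2/t^2\big).$$
Its size is at most about $(n-1)\ln(1/t)$. If a step has an error ratio that is small but much larger than $t$, then this step and the next together decrease $\Phi_t$ by almost $\ln4$. Hence only about $(n-1)\ell$ steps have ratio above $2^{-\ell}$. Integrating over $\ell$ gives (3).

## 2. Preliminaries

The methods are affine invariant, so from now on $x^*=0$ and $A=I$. We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm and $\|\cdot\|_*$ for the nuclear norm. Put
$$d=n-1,\quad r_k=r(x_k),\quad\delta_k=Mr_k,\quad u_k=\frac{s_k}{|s_k|},\quad\rho_k=|(B_k-I)u_k|.$$
Let $J_k=\int_0^1\nabla^2f(x_k+\tau s_k)\,d\tau$, so that $y_k=J_ks_k$. For a unit step,
$$-g_{k+1}=(B_k-J_k)s_k.\tag{4}$$
If a run reaches $x^*$, it stops. Sums then range over the steps taken, and all later $r_k,\rho_k$ are zero.

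On the convex set $\{f\le f(x_k)\}$ the Hessian lies between $(1+\delta_k)^{-1}I$ and $(1+\delta_k)I$. On this set we therefore have
$$|x|\le\sqrt{1+\delta_k}\,r(x),\qquad r(x)\le\sqrt{1+\delta_k}\,|\nabla f(x)|.\tag{5}$$

**Lemma 3.**

(i) If $r_{k+1}\le r_k$, then $(1+\delta_k)^{-1}I\preceq J_k\preceq(1+\delta_k)I$. If moreover $\alpha_k=1$ and $\delta_k\le1$, then $r_{k+1}\le4(\rho_k+\delta_k)r_k$.

(ii) Let $p=-B_k^{-1}g_k$ and $\beta=u_k^TB_ku_k$. If $2\beta>1+\delta_k$, then
$$f(x_k+p)\le f(x_k)-\Big(\beta-\frac{1+\delta_k}2\Big)|p|^2.$$

*Proof.* (i) The first claim follows from convexity of the sublevel set. By (4), $|g_{k+1}|\le(\rho_k+\delta_k)(|x_k|+|x_{k+1}|)$. Now apply (5).

(ii) Suppose the ray $x_k+\alpha p$ leaves the sublevel set at $\bar\alpha>0$. On $[0,\bar\alpha]$,
$$f(x_k+\alpha p)-f(x_k)\le\big(-\alpha\beta+\tfrac12(1+\delta_k)\alpha^2\big)|p|^2.$$
The left side vanishes at $\bar\alpha$, so $\bar\alpha>1$. Take $\alpha=1$. ∎

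### The update with $y=s$

Let $\bar B_{k+1}$ be the result of (1) with $y_k$ replaced by $s_k$. Drop the index $k$ and put $\psi=1-\phi$. In an orthonormal basis starting with $u$,
$$B=\begin{pmatrix}\beta&v^T\\v&Q\end{pmatrix},\qquad\bar B=\begin{pmatrix}1&0\\0&D\end{pmatrix},\qquad D=Q-\psi\frac{vv^T}\beta.\tag{6}$$
We also regard $v$ as a vector of $\mathbb R^n$ orthogonal to $u$. Write
$$E=B-I,\quad F=D-I,\quad a=\beta-1,\quad S=Q-\frac{vv^T}\beta,\quad\xi=\frac{v^TS^{-1}v}\beta.$$
Then $\rho^2=a^2+|v|^2$. We need three standard facts.

**Spectral bounds** [4]. We have $S\preceq D\preceq Q$, and $S^{-1}$ is a principal submatrix of $B^{-1}$. So any interval $[l,U]$ containing $1$ and the spectrum of $B$ contains the spectrum of $\bar B$. Apply this in coordinates where $J_k=I$. If $(1+\delta)^{-1}I\preceq J_k\preceq(1+\delta)I$ and $0<l\le1\le U$, we get
$$lI\preceq B_k\preceq UI\ \Longrightarrow\ (1+\delta)^{-2}lI\preceq B_{k+1}\preceq(1+\delta)^2UI.\tag{7}$$
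The eigenvalues of $B_k$ and $B_{k+1}$ relative to $J_k$ also lie in the enlarged interval.

**Perturbation.** If $\|J_k-I\|\le\delta\le1/2$, then $ys^T/y^Ts$ and $yy^T/y^Ts$ differ from $uu^T$ by matrices of rank at most two and norm at most $C\delta$. Hence
$$\|B_{k+1}-\bar B_{k+1}\|_*\le C(1+\|B_k\|)\delta.\tag{8}$$

**Classical potentials** (compare [2, 17]). We have $\det B=\beta\det S$, $\det D=(1+\phi\xi)\det S$ and $u^TB^{-1}u=(1+\xi)/\beta$. Therefore
$$\Psi(B)-\Psi(\bar B)=\omega(\beta)+\psi|v|^2/\beta+\ln(1+\phi\xi),\tag{9}$$
$$\Psi(B^{-1})-\Psi(\bar B^{-1})=\omega(1/\beta)+\xi/\beta\qquad\text{if }\phi=0.\tag{10}$$

Both the upper and the lower bound rest on the following identities.

**Lemma 4.** Let $h(z)=\det(F-zI)/\det(E-zI)$. Let $\lambda_j$ be the eigenvalues of $E$, and let $w_j$ be the squared coordinates of $u$ in an orthonormal eigenbasis. Then
$$h(z)=u^T(E-zI)^{-1}\Big(u+\frac\psi\beta v\Big)=\sum_j\frac{\pi_j}{\lambda_j-z},\tag{11}$$
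$$\frac1{h(z)}=a-z-\theta(z)\,v^T(F-zI)^{-1}v,\tag{12}$$
where $\theta(z)=\phi+\psi(1+z)/\beta$ and $\pi_j=\theta(\lambda_j)w_j$. The $\pi_j$ are nonnegative and sum to one.

*Proof.* The matrix $X=(I-\psi vu^T/\beta)(E-zI)$ has determinant $\det(E-zI)$ and lower right block $F-zI$. By Cramer's rule $h(z)=u^TX^{-1}u$, which is the first equality in (11).

The second equality follows from $u+\psi v/\beta=\phi u+\psi Bu/\beta$. The claim on the $\pi_j$ follows from $1+\lambda_j>0$ and $\sum_j(1+\lambda_j)w_j=\beta$.

Finally, taking a Schur complement gives
$$\det(E-zI)=(a-z)\det\Big(F-zI+\Big(\frac\psi\beta-\frac1{a-z}\Big)vv^T\Big).$$
The rank-one determinant formula yields (12), because $1-\psi(a-z)/\beta=\theta(z)$. ∎

## 3. The two-step inequality

Fix $t\in(0,1]$. We have
$$\Phi_t(B)=\ln|\det(B-I-\mathrm itI)|-n\ln t\ge0.$$
The derivative of $\Phi_t$ in a symmetric direction $X$ is $\operatorname{Re}\operatorname{tr}((E-\mathrm itI)^{-1}X)$. Thus
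$$|\Phi_t(B)-\Phi_t(B')|\le\|B-B'\|_*/t.\tag{13}$$
Only the $d$ eigenvalues of $D$ contribute to $\Phi_t(\bar B)$, and an eigenvalue $b$ contributes at most $\ln(2(1+b)/t)$. Since $\det(I+D)\le\det(I+Q)\le\det(I+B)$,
$$\Phi_t(\bar B)\le d\ln(2/t)+\ln\det(I+B).\tag{14}$$

Define $m_k=\exp\big(\Phi_t(\bar B_{k+1})-\Phi_t(B_k)\big)$. By (11), at every step,
$$0<m_k=t|h(\mathrm it)|\le1.\tag{15}$$

**Lemma 5.** Suppose $\alpha_k=1$, $\|J_k-I\|\le\delta_k$, $t\le\rho_k\le\frac12$, $g_{k+1}\ne0$ and $\rho_{k+1}\le\frac12$. Then
$$m_km_{k+1}\le\frac14+2\rho_k+6\rho_{k+1}+\frac{7t+4\delta_k}{\rho_k}+\frac{\|B_{k+1}-\bar B_{k+1}\|}t.$$

*Proof.* Drop the index $k$ and write $+$ for $k+1$. Put
$$R=t(B-I-\mathrm itI)^{-1},$$
and define $\bar R$ and $R_+$ in the same way from $\bar B$ and $B_+$. These complex symmetric matrices have norm at most $1$, and $\|RE\|\le t$.

Since $|v|\le\rho$ and $\beta\ge1/2$, (11) gives
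$$m\le|u^TRu|+2\rho,\qquad\text{and likewise}\qquad m_+\le|u_+^TR_+u_+|+2\rho_+.\tag{16}$$
Consider the unit vector $q=Eu/\rho=(a,v)/\rho$, and let $\gamma=u^Tq=a/\rho$.

*The first step contributes a factor $1-\gamma^2$.* We have $|Rq|\le t/\rho$. The vector $p=u-\gamma q$ satisfies $|p|^2=1-\gamma^2$ and
$$u^TRu=p^TRp+\gamma(u+p)^TRq.$$
Hence
$$m\le1-\gamma^2+2t/\rho+2\rho.\tag{17}$$

*The second step contributes a factor $\gamma^2$.* Let $G=v^T(F-\mathrm itI)^{-1}v$. By (6),
$$|q^T\bar Rq|\le\gamma^2+t|G|/\rho^2.$$
Since $\beta\le3/2$, we have $|\theta(\mathrm it)|\ge2/3$. So (12) and (15) give
$$m|G|\le\tfrac32(m|a|+mt+t)\le\tfrac92\rho.$$
Combining this with (17) and $\gamma^2(1-\gamma^2)\le1/4$, we obtain
$$m\,|q^T\bar Rq|\le\tfrac14+2\rho+7t/\rho.\tag{18}$$

*The next direction is close to $q$.* For nonzero vectors, $\big|x/|x|-x'/|x'|\big|\le2|x-x'|/|x'|$. By (4), the unit vector $-g_+/|g_+|$ is therefore within $2\delta/\rho$ of $q$. It is also the normalization of $B_+u_+$, so it is within $2\rho_+$ of $u_+$.

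The resolvent identity gives $\|R_+-\bar R\|\le\|B_+-\bar B\|/t$. So (16) yields
$$m_+\le|q^T\bar Rq|+4\delta/\rho+6\rho_++\|B_+-\bar B\|/t.$$
Multiply by $m\le1$ and use (18). ∎

## 4. From square summability to the exact rate

The next proposition turns the estimates of the classical analysis into (3).

**Proposition 6.** Assume (2) and $\phi_k\in[0,1]$. Suppose that for some $K\ge n$:

- **(H1)** $r_k$ is nonincreasing, and $\alpha_k\ne1$ for at most $K$ indices;
- **(H2)** $\ln\det(I+B_k)\le K$ for all $k$;
- **(H3)** $\sum_k\big(\delta_k+\min\{\rho_k^2,1\}\big)\le K$.

Then (3) holds.

*Proof.* **Step 1: a linear rate.** Call step $j$ *regular* if $\alpha_j=1$ and $\rho_j,\delta_j\le1/16$. At most $CK$ steps are not regular. By Lemma 3(i), each regular step at least halves $r_j$. Hence
$$r_{j+l}\le2^{CK-l}r_j,\qquad\sum_{l\ge j}r_l\le CKr_j.\tag{19}$$

For real $\ell\ge0$, let $N(\ell)$ be the number of steps with $r_{j+1}>2^{-\ell}r_j$. Then
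$$\log_2\frac{r_0}{r_k}=\int_0^\infty\#\{j<k:r_{j+1}\le2^{-\ell}r_j\}\,d\ell\ge\int_0^\infty(k-N(\ell))_+\,d\ell.$$
Consequently,
$$N(\ell)\le P\ell+P_0\ \text{ for all }\ell\ge0\quad\Longrightarrow\quad\log_2\frac{r_0}{r_k}\ge\frac{(k-P_0)_+^2}{2P}.\tag{20}$$

**Step 2: the total decrease of $\Phi_t$.** Fix $\ell\ge0$ and $0<\varepsilon\le\varepsilon_0$, where $\varepsilon_0<1$ is a small absolute constant. Set $t=\varepsilon2^{-\ell-3}$, and let $\tau(t)$ be the first index with $r_j\le tr_0$.

Since $\delta_0\le K$, (19) provides an index $j_0\le\tau(t)+CK$ with $e^K\delta_{j_0}\le t$. By (H2), $1+\|B_j\|\le e^K$. Therefore (8) and (19) give
$$\sum_{j\ge j_0}\frac{\|B_{j+1}-\bar B_{j+1}\|_*}t\le CK.\tag{21}$$
Telescoping with (13), (14) and $\Phi_t\ge0$, we get
$$\sum_{j>j_0}\ln\frac1{m_j}\le\Phi_t(\bar B_{j_0+1})+CK\le d\ell\ln2+\frac{CK}\varepsilon.\tag{22}$$
Every term on the left is nonnegative by (15). If the run has stopped by time $j_0$, the sum is empty.

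**Step 3: counting slow steps.** Let $\mathcal A$ be the set of $j>j_0$ such that steps $j$ and $j+1$ are regular and $r_{j+1}>2^{-\ell}r_j$. Then $N(\ell)\le\tau(t)+CK+|\mathcal A|$.

For $j\in\mathcal A$, Lemma 3(i) and $\delta_j\le t$ give $\rho_j\ge2^{-\ell-3}=t/\varepsilon$. Apply Lemma 5 and the inequalities $\rho\le\varepsilon+\rho^2/\varepsilon$ and $\ln(\frac14+x)\le-\ln4+4x$. This gives
$$\ln\frac1{m_j}+\ln\frac1{m_{j+1}}\ge\ln4-C\Big(\varepsilon+\frac{\rho_j^2+\rho_{j+1}^2}\varepsilon+\frac{\|B_{j+1}-\bar B_{j+1}\|}t\Big).$$
Sum over $j\in\mathcal A$. Each $m_j$ occurs at most twice, so (H3), (21) and (22) give
$$(\ln4-C\varepsilon)|\mathcal A|\le d\ell\ln4+CK/\varepsilon.$$
For $\varepsilon_0$ small enough, it follows that
$$N(\ell)\le\tau(t)+(1+C\varepsilon)d\ell+CK/\varepsilon.\tag{23}$$

**Step 4: removing $\tau(t)$.** By (19), $\tau(t)\le\log_2(1/t)+CK$. So (23) with $\varepsilon=\varepsilon_0$ gives $N(\ell)\le C(d\ell+K)$ for all $\ell$. By (20), this improves the bound on $\tau$ to
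$$\tau(t)\le CK+C\sqrt{d\log_2(1/t)}\qquad(0<t\le1).$$
For $t=\varepsilon2^{-\ell-3}$, the right side is at most $\varepsilon d\ell+CK/\varepsilon$. Substituting in (23) and using (20) again,
$$\log_2\frac{\Delta_0}{\Delta_k}=2\log_2\frac{r_0}{r_k}\ge\frac{(k-CK/\varepsilon)_+^2}{(1+C\varepsilon)d}.$$
If $\sqrt{K/k}\le\varepsilon_0$, the choice $\varepsilon=\sqrt{K/k}$ gives (3). Otherwise (3), with $C\ge1/\varepsilon_0$, follows from $\Delta_k\le\Delta_0$. ∎

## 5. Proof of Theorem 1

It suffices to verify (H1)–(H3) with a constant multiple of $K$. The tools in this section come from [2, 6, 17].

### Part (a)

We prove by induction on $N$ that
$$r_0\ge\dots\ge r_N,\qquad\sum_{j\le N}\delta_j\le1/10.\tag{24}$$
This holds for $N=0$ if $c$ is small. Assume it for $N$.

*Spectrum and descent.* By (7) and $e^{1/5}<4/3$, the eigenvalues of $B_j$ lie in $[\frac34,\frac43\kappa]$ for $j\le N$. Lemma 3(ii) and (5) give
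$$\Delta_j-\Delta_{j+1}\ge\tfrac14g_j^TB_j^{-1}g_j\ge\frac{\Delta_j}{4\kappa}\qquad(j\le N).\tag{25}$$
In particular $r_{N+1}\le r_N$. By (7) again, the same interval contains the eigenvalues of $B_{N+1}$, and those of $B_j$ and $B_{j+1}$ relative to $J_j$ for $j\le N$.

*Ratios of successive steps.* Fix $j\le N$. For this paragraph use coordinates in which $J_j=I$, so that $B_{j+1}=\bar B$. By (4) and (6), $s_{j+1}=|s_j|(a,D^{-1}v)$. Let $\sigma_j=|s_{j+1}|/|s_j|$ in these coordinates. From $D\succeq S\succeq\frac34I$ and $(1+\xi)/\beta\le\frac43$ we get
$$\sigma_j^2\le(\beta-1)^2+\tfrac43\beta\xi,\qquad\xi\le\tfrac43\beta,\qquad|v|^2/\beta\ge\tfrac34\xi.$$
The decrease in (9) is thus at least $\omega(\beta)+\frac34\ln(1+\xi)$. Both this quantity and the decrease in (10) are at least $c\ln(1+\sigma_j^2)$:

- If $\frac34\le\beta\le2$, both are at least $c((\beta-1)^2+\xi)$.
- If $\beta>2$, both are at least $c\ln\beta$, while $\sigma_j\le2\beta$.

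For BFGS use the potential $\Psi(J_j^{1/2}B_j^{-1}J_j^{1/2})$. For general $\phi_j$ use $\Psi(J_j^{-1/2}B_jJ_j^{-1/2})$. In each case the initial value is at most $CK$. Replacing $J_j$ by $J_{j+1}$ multiplies each relative eigenvalue by $1+O(\delta_j)$, so it changes the potential by at most $CK\delta_j$. Telescoping gives
$$\sum_{j\le N}\ln(1+\sigma_j^2)\le CK.$$

*From $\sigma_j$ to $\rho_j$.* Return to the coordinates with $A=I$. There $|s_{j+1}|\le2\sigma_j|s_j|$, and $(B_j-J_j)s_j=B_{j+1}s_{j+1}$ by (4). With $\chi_j=\delta_j+4\sigma_j$ we obtain
$$\rho_j\le\chi_j\max\{1,\rho_{j+1}\},\qquad\sum_{j\le N}\ln(1+\chi_j^2)\le CK.$$
Write $\ln^+=\max\{\ln,0\}$. The first inequality implies
$$\mathbf 1[\rho_j>1]\le\ln^+(e\chi_j)+\ln^+\rho_{j+1}-\ln^+\rho_j.$$
We have $\ln^+(e\chi)\le C\ln(1+\chi^2)$ and $\rho_{N+1}\le2\kappa$. Summing shows that at most $CK$ indices $j\le N+1$ have $\rho_j>1$. Since
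$$\min\{\rho_j^2,1\}\le\mathbf 1[\rho_{j+1}>1]+\min\{\chi_j^2,1\},$$
we conclude that
$$\sum_{j\le N}\min\{\rho_j^2,1\}\le CK.\tag{26}$$

*Closing the induction.* By (24), (26) and Lemma 3(i), all but $CK$ of the steps $j\le N$ halve $r_j$. Hence $\sum_{j\le N+1}\delta_j\le CK\delta_0$. By (25), the same sum is at most $C\kappa\delta_0$. So (24) holds for $N+1$ if the constant $c$ in the theorem is small enough.

Now (H1)–(H3) follow from (24), (26) and the spectral bounds. ∎

### Part (b)

Here constants may depend on $c_1,c_2$. Theorem 4.1 of [6] states that, for BFGS with Armijo–Wolfe steps on a $\mu$-strongly convex function with $L$-Lipschitz gradient,
$$\frac{\Delta_k}{\Delta_0}\le\Big(1-\frac{2c_1(1-c_2)}\kappa e^{-\Psi_L/k}\Big)^k\qquad(k\ge1),$$
where $\Psi_L=\Psi(B_0/L)$ in the original coordinates. Hence $\sum_k\delta_k\le CMr_0(\kappa+\Psi_L)\le CK$.

In the coordinates with $A=I$, the identity of Byrd and Nocedal [2] and Lemma 3(i) give
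$$\Psi(B_{k+1})-\Psi(B_k)=\frac{|y|^2}{y^Ts}-\frac{|B_ks|^2}{s^TB_ks}+\ln\frac{s^TB_ks}{y^Ts}\le2\delta_k-\omega(\beta)-\frac{|v|^2}\beta.$$
Since $\omega(\beta)+|v|^2/\beta\ge c\min\{\rho_k^2,1\}$, we obtain (H3) and $\Psi(B_k)\le CK$. Then (H2) follows from $\ln\det(I+B)\le\operatorname{tr}B\le2\Psi(B)+2n$.

Finally, suppose that $\rho_k$ and $\delta_k$ are below a small constant. Let $p=-B_k^{-1}g_k$, so that $g_k^Tp=-\beta|p|^2$ with $|\beta-1|\le\rho_k$. Since $c_1<1/2$, Lemma 3(ii) shows that the unit step satisfies the first line-search condition. It also satisfies the second, because
$$|\nabla f(x_k+p)^Tp|\le(\rho_k+\delta_k)|p|^2\le c_2\beta|p|^2.$$
By (H3), at most $CK$ steps are not unit steps. The line search makes $r_k$ nonincreasing, so (H1) holds. ∎

### Part (c)

Multiply the difference between $f$ and its quadratic Taylor polynomial at $x^*$ by a smooth cutoff supported in a small ball. This gives a strongly convex function that satisfies (2) and equals $f$ near $x^*$. A tail of the run is a run on this function.

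The numbers $\delta_k$ and $\|J_k-I\|$ are summable. By (7), $B_k$ and $B_k^{-1}$ are bounded. By (8) and (9),
$$\Psi(B_{k+1})\le\Psi(B_k)-c'\rho_k^2+C'\|J_k-I\|$$
for large $k$, with $c',C'>0$ depending on the run. Hence $\sum_k\rho_k^2<\infty$. By Lemma 3(ii), $r_k$ is eventually nonincreasing. Proposition 6 therefore applies to a tail of the run with some finite $K$. ∎

## 6. Proof of Theorem 2

We construct runs for $f(x)=|x|^2/2$ with $I\preceq B_0\preceq2I$. A linear change of variables turns them into runs with $B_0=I$ and $\frac12I\preceq A\preceq I$. On this function $B_{k+1}=\bar B_{k+1}$. Any initial direction $u_0$ is realized by $x_0=-B_0u_0$, and
$$|x_{k+1}|/|x_k|=\rho_k/|B_ku_k|\ge\rho_k/2.\tag{27}$$

The construction has $d$ phases. In phase $p$, the $p$-th nonzero eigenvalue of $B_k-I$ is halved at each step, and it determines the error ratio. The component of $u_k$ along the next eigenvector grows from a tiny initial value and takes over just as the phase ends.

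In this section $O(\cdot)$ hides constants that depend only on $d$. We write $X\approx Y$ for $X=(1+O(\eta))Y$.

**Lemma 7.** Let $\eta>0$ be sufficiently small. Suppose $E=B-I$ has eigenvalues $0=\lambda_0<\lambda_1<\dots<\lambda_d$, with $\lambda_d\le2\eta$ and $\lambda_i\le300\eta\lambda_{i+1}$ for $i<d$. Suppose the weights $w_0,\dots,w_d$ of $u$ are positive and $w_0\ge1/10$. Put $W_i=w_0+\dots+w_i$.

After one step with any $\phi\in[0,1]$, the new eigenvalues are $0$ and $\lambda_i'\in(\lambda_{i-1},\lambda_i)$ for $1\le i\le d$. For a common factor $Z>0$, the new eigenvalues and weights satisfy
$$\lambda_i'\approx\lambda_i\frac{W_{i-1}}{W_i},\qquad Zw_0'=\Big(\sum_jw_j\lambda_j\Big)^2,\qquad Zw_i'\approx\lambda_i^2\frac{w_iW_{i-1}}{W_i^3}.$$

*Proof.* In (11) we have $\pi_j\approx w_j$. The function $h$ has one zero in each interval $(\lambda_{i-1},\lambda_i)$, and these $d$ zeros are the eigenvalues of $F$. At $z=\lambda_i'$,
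$$\sum_{j<i}\frac{\pi_j}{z-\lambda_j}=\frac{\pi_i}{\lambda_i-z}+\sum_{j>i}\frac{\pi_j}{\lambda_j-z}.$$
This implies $\pi_0/z\le1/(\lambda_i-z)$, so $z\ge\lambda_i/12$. The left side is therefore $\approx W_{i-1}/z$, and the last sum is $O(\eta/\lambda_i)$. Hence $w_i/(\lambda_i-z)\approx W_{i-1}/z$, which gives
$$z\approx\lambda_iW_{i-1}/W_i,\qquad\lambda_i-z\approx\lambda_iw_i/W_i.$$
In the same way,
$$h'(z)=\sum_j\frac{\pi_j}{(\lambda_j-z)^2}\approx\frac{W_{i-1}}{z^2}+\frac{w_i}{(\lambda_i-z)^2}\approx\frac{W_i^3}{\lambda_i^2w_iW_{i-1}}.$$

Let $v_i$ be the coordinate of $v$ along the corresponding eigenvector of $F$. Comparing residues in (12) gives $v_i^2=1/(\theta(z)h'(z))\approx1/h'(z)$. The next step is parallel to $(a,D^{-1}v)$, where $a=\sum_jw_j\lambda_j$. Its squared coordinates are $a^2$ and $v_i^2/(1+\lambda_i')^2$, which proves the formulas for the weights. ∎

### Part (a)

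**The target orbit.** Let $T$ be a large integer, and put
$$\eta=T^{-3d-1},\qquad\Lambda_i=\eta^{d+1-i}\quad(1\le i\le d).$$
Write each time $0\le l<dT$ as $l=(p-1)T+j$ with $0\le j<T$, and call $p$ its phase. Set
$$b_l=\Lambda_p2^{-j},\qquad\nu_l=\begin{cases}2,&j<T-1,\\1,&j=T-1.\end{cases}$$
For $2\le i\le d$, define target weights backward in time by
$$\hat w_i((i-1)T)=\tfrac12,\qquad\hat w_i(l+1)=\nu_l(\Lambda_i/b_l)^2\,\hat w_i(l)\quad(0\le l<(i-1)T).$$
By backward induction,
$$0<\hat w_i(l)\le(b_l/\Lambda_i)^2\le\eta^2\qquad(l<(i-1)T).\tag{28}$$
Start from $B_0=I+\operatorname{diag}(0,\Lambda_1,\dots,\Lambda_d)$. Choose $u_0$ with $w_1=\frac12$, with $w_i=\hat w_i(0)$ for $i\ge2$, and with the remaining weight on $w_0$.

**The induction hypothesis.** At a time $l$ in phase $p$, define the errors
$$e_1=|w_p-\tfrac12|,\qquad e_2=\max\Big\{\Big|\ln\frac{\lambda_p}{b_l}\Big|,\ \max_{i>p}\Big|\ln\frac{\lambda_i}{\Lambda_i}\Big|\Big\},\qquad e_3=\max_{i>p}\Big|\ln\frac{w_i}{\hat w_i(l)}\Big|.$$
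Empty maxima are zero. Let $\bar e=\eta+e_1+e_2+e_3$, so that $\bar e=\eta$ initially. We show that for large $T$ the following hold at all times $l<dT$:

- **(I1)** $\bar e\le1/100$.
- **(I2)** All weights are positive, $w_0\ge1/10$, and $w_i\le\eta$ for $1\le i<p$ unless $l=iT$.
- **(I3)** $\Lambda_i2^{-T}/100\le\lambda_i\le3\Lambda_i2^{-T}$ for $1\le i<p$.

They hold at $l=0$. Assume them up to a time $l<dT-1$. By (I1)–(I3), Lemma 7 applies.

For $i>p$, (28) gives $w_i=O(\lambda_p^2/\lambda_i^2)$. For $i<p$ we have $\lambda_i=O(\eta\lambda_p)$. Consequently
$$\sum_iw_i\lambda_i\approx w_p\lambda_p,\qquad W_{p-1}\approx1-w_p,\qquad W_i\approx1\quad(i\ge p).$$
Lemma 7 now gives
$$\lambda_p'\approx(1-w_p)\lambda_p,\qquad\lambda_i'\approx\lambda_i\quad(i>p).\tag{29}$$
It also shows that the new weights are proportional to positive numbers $\tilde w_i=Zw_i'/(w_p\lambda_p^2)$ with
$$\tilde w_0\approx w_p,\qquad\tilde w_p\approx1-w_p,\qquad\tilde w_i=O(\eta^2)\quad(1\le i<p),$$
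$$\tilde w_i\approx\frac{w_i\lambda_i^2}{w_p\lambda_p^2}\quad(i>p).$$
By the recursion for $\hat w_i$, the last relation implies
$$\Big|\ln\frac{\tilde w_i}{(2/\nu_l)\hat w_i(l+1)}\Big|\le e_3+O(\eta+e_1+e_2)\qquad(i>p).\tag{30}$$

**A step inside a phase ($j<T-1$).** By (28) and (30), $\tilde w_i=O(\eta^2)$ for $i>p$, so $\sum_i\tilde w_i\approx1$. Thus (I2) persists, and the new errors satisfy
$$e_1'\le e_1+O(\eta),\qquad e_2'\le e_2+O(\eta+e_1),\qquad e_3'\le e_3+O(\eta+e_1+e_2).\tag{31}$$

**A step between phases ($j=T-1$).** Now (30) gives $\tilde w_{p+1}=1+O(\bar e)$, and $\sum_i\tilde w_i=2+O(\bar e)$. Hence
$$w_0',\,w_p'=\tfrac14+O(\bar e),\qquad w_{p+1}'=\tfrac12+O(\bar e),$$
and $w_i'=(1+O(\bar e))\hat w_i(l+1)$ for $i>p+1$. With (29), this shows that the errors for phase $p+1$ satisfy $\bar e'=O(\bar e)$.

**Closing the induction.** The recursion (31) is triangular, so $\bar e$ grows by a factor $O(T^3)$ over one phase. Up to time $l+1$ we therefore have $\bar e=O(T^{3d}\eta)=O(1/T)$. This proves (I1), and it also proves (I2) after a change of phase.

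For (I3), note that at time $iT-1$ the eigenvalue $\lambda_i$ is within a factor $e^{1/100}$ of $2\Lambda_i2^{-T}$. By Lemma 7 and $w_0\ge1/10$, each of the next two steps multiplies it by a number in $[1/11,1]$. By (I2), each later step multiplies it by a number in $[1-O(\eta),1]$. Since $dT\eta\to0$, (I3) follows.

**The rate.** By (I1) and (27),
$$|x_{l+1}|/|x_l|\ge\sqrt{w_p}\,\lambda_p/2\ge b_l/4.$$
Given $k$, take $T=\lceil k/d\rceil$. Since every $b_l/4$ is less than one,
$$\frac{\Delta_k}{\Delta_0}\ge\prod_{l<dT}\Big(\frac{b_l}4\Big)^2\ge\Big(\frac{\eta^d}4\Big)^{2dT}2^{-dT(T-1)}\ge2^{-k^2/d-O(k\ln k)}.\qquad∎$$

In this example $\delta_l=0$ and $\rho_l\le\eta$. For large $k$, all its unit steps are therefore accepted by the line search of Theorem 1(b). The constant $1/(n-1)$ is thus optimal there as well.

### Part (b)

Two-variable quadratics with unit steps were studied by Powell [12]. We use Lemma 7 with $d=1$ and $\eta=\lambda_1$. Writing $\lambda=\lambda_1$ and $w=w_1\in[0.3,0.7]$, it gives
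$$w'=1-w+O(\lambda),\qquad\lambda'=(1-w)\lambda\,(1+O(\lambda)).$$
Fix a small $\lambda(0)>0$ and let $w(0)$ range over $[0.4,0.6]$. By induction, $w(k)\in[0.3,0.7]$ and $\lambda(k)\le(3/4)^k\lambda(0)$.

Hence $(-1)^k(w(k)-\frac12)$ converges uniformly to a continuous function of $w(0)$. This function differs from $w(0)-\frac12$ by $O(\lambda(0))$, so it vanishes for some $w(0)$.

For that choice, $w(k)=\frac12+O((3/4)^k)$, so $2^k\lambda(k)$ converges to a positive limit. Since
$$|x_{k+1}|/|x_k|=\sqrt{w(k)}\,\lambda(k)\,(1+O(\lambda(k))),$$
we obtain $\Delta_k=2^{-k^2+O(k)}$. The example embeds in $\mathbb R^n$ by adding identity blocks and zero coordinates. ∎
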